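# On the top third of the tautological ring of $\mathcal M_g$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $g\ge 3k+4$ the tautological group $R^{g-2-k}(\mathcal M_g)$ is dual to $R^k(\mathcal M_g)$, has dimension $p(k)$, and is presented by the Faber–Zagier relations. For $g\ge 3k+5$ the duality holds on all fibre powers of the universal curve. Looijenga's vanishing and socle theorems correspond to $k\le 0$.

## 1. Results

Let $g\ge2$ and let $\mathcal C_g^n$ be the $n$-th fibre power of the universal curve over $\mathcal M_g$. Its tautological ring $R^\bullet(\mathcal C_g^n)$ is the subring of the rational Chow ring generated by the classes $\kappa_a$, the relative canonical classes $K_1,\dots,K_n$ and the diagonals. A partition $P$ of $\{1,\dots,n\}$ defines a diagonal $\Delta_P:\mathcal C_g^{|P|}\to\mathcal C_g^n$. By a *standard class* we mean the direct image under $\Delta_P$ of a monomial in the $\kappa_a$ ($a\ge1$) and the $K_C$ ($C\in P$). These classes span the ring.

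Looijenga [10] proved that the ring vanishes above degree $g+n-2$ and has dimension at most one in that degree, and Faber [5] showed that the dimension is one. We determine the groups below the top, in a range that is independent of $n$.

**(1.1) Theorem.** *If $g\ge 3k+5$, then for every $n\ge0$ the product*
$$R^k(\mathcal C_g^n)\times R^{g+n-2-k}(\mathcal C_g^n)\to R^{g+n-2}(\mathcal C_g^n)\cong\mathbb Q$$
*is a perfect pairing, and the standard classes of degree $k$ form a basis of the first factor.*

Faber [4] conjectured this duality for $\mathcal M_g$ in all degrees and verified it for $g\le23$. Pixton [14] has shown that it fails for $g=25$. Pandharipande and Pixton [11] proved the Faber–Zagier relations and conjectured that there are no others. That is known in degrees $d\ge g-2$, and it is reported in [15] for $5d<2g$. We know of no published determination of even $R^{g-3}(\mathcal M_g)$ for general $g$. Write $p(k)$ for the number of partitions of $k$.

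**(1.2) Theorem.** *If $g\ge3k+4$, then $R^k(\mathcal M_g)$ and $R^{g-2-k}(\mathcal M_g)$ are dual under the product and have dimension $p(k)$. Every relation among the $\kappa$ classes in degree $g-2-k$ is a linear combination of Faber–Zagier relations.*

Both theorems are false for $3k>g$, since $\kappa_k$ is then a polynomial in lower $\kappa$ classes [8]. We do not reach this bound exactly: for each $g$, at most two values of $k$ remain undecided.

The theorems are deduced from a statement about the space $\mathcal M_{g,n}$ of curves with distinct points. Let $\Lambda_n=\mathbb Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]$. It maps to the Chow ring of $\overline{\mathcal M}_{g,n}$, with the Arbarello–Cornalba convention for $\kappa_a$, and onto $R^\bullet(\mathcal M_{g,n})$. Let $\mathcal I_n\subset\Lambda_n$ be the ideal generated by the monomials $\Psi_s=\prod_{l\ne s}\psi_l$, and put $\mathcal I_0=\Lambda_0$. We write
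$$\langle\alpha\rangle=\int_{\overline{\mathcal M}_{g,n}}\alpha\,\lambda_g\lambda_{g-1}.$$
The class $\lambda_g\lambda_{g-1}$ vanishes off the locus of curves with rational tails [5], and $\Psi_s$ vanishes on the boundary divisors of that locus for reasons of dimension [3]. So for $\beta\in\mathcal I_n$ the number $\langle\alpha\beta\rangle$ depends only on the restriction of $\alpha$ to $\mathcal M_{g,n}$.

**(1.3) Theorem.** *If $3d>2g$, then for every $n\ge0$ the pairing $R^d(\mathcal M_{g,n})\times\mathcal I_n^{g+n-2-d}\to\mathbb Q$ is perfect, and the Faber–Zagier relations span the kernel of $\Lambda_n^d\to R^d(\mathcal M_{g,n})$. Hence for $g\ge3j+4$ the dimension of $R^{g-1-j}(\mathcal M_{g,n})$ is the coefficient of $q^j$ in*
$$\frac{n-(n-1)q}{(1-q)^n}\prod_{a\ge1}\frac1{1-q^a}.$$

The case $j<0$ is due to Ionel [7] and the case $j=0$ to Buryak, Shadrin and Zvonkine [3]. The theorem proves, in degrees above $2g/3$, the "generalized perfect pairing" property formulated in [3]. For example, $\dim R^{g-2}(\mathcal M_{g,n})=n^2+1$ when $g\ge7$.

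The geometric input consists of Pixton's form of the Faber–Zagier relations [13, 12, 9] and Faber's formula for the numbers $\langle\alpha\rangle$ [6, 2, 3]. The link between the series in those relations and the $A_2$ singularity is well known [12, 1]. We use it in the form of a Borel transform, which turns these series into trigonometric polynomials. The key lemma (2.4) solves a Padé problem for those polynomials exactly. It makes the relations triangular, and a Wronskian argument of classical type then finds the possible leading terms.

We work over $\mathbb C$. We put $(a)_i=\Gamma(a+i)/\Gamma(a)$ and $\mathbb N=\{0,1,\dots\}$, and $\doteq$ denotes equality up to a nonzero rational factor. Ideals in power series rings are taken to be closed.

## 2. Proofs

**(2.1)** Fix $n$ and $d$, and put
$$N=2g-2+n,\qquad j=g-1-d,\qquad e=3d-g-1.$$
Let $\kappa_{i_1,\dots,i_r}\in\Lambda_n$ be the usual polynomial representing the direct image of $\psi_{n+1}^{i_1+1}\cdots\psi_{n+r}^{i_r+1}$. With $\kappa_0=N$, it is determined by
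$$\kappa_{i_1,\dots,i_r,a}=\kappa_a\kappa_{i_1,\dots,i_r}+\sum_s\kappa_{i_1,\dots,i_s+a,\dots,i_r}.$$

Let $\mathcal O=\mathbb Q[[x_1,x_2,\dots]]$, completed for the grading $\deg x_i=i$. Put $x_0=1$ and $\mathcal P=\mathcal O[[\psi_1,\dots,\psi_n]]$. Define a graded map from $\mathcal P$ to the completion of $\Lambda_n$, linear over the $\psi_l$, by
$$\operatorname{cl}(x_{i_1}\cdots x_{i_r})=\kappa_{i_1,\dots,i_r}/(N)_r .$$
By the recursion, this formula is compatible with $x_0=1$ and $\operatorname{cl}$ is bijective. The recursion also gives
$$\kappa_a\operatorname{cl}(X)=\operatorname{cl}\big((Nx_a-\partial_a)X\big)\qquad(a\ge1),\tag{1}$$
where $\partial_a$ is the derivation with $\partial_ax_i=x_{i+a}-x_ax_i$ and $\partial_a\psi_l=0$.

We use Faber's formula in the form given in [3, §2]. It says that there is a constant $c_0\ne0$, depending only on $g$ and $n$, such that
$$\Big\langle\operatorname{cl}\Big(\prod_s x_{i_s}\prod_l\psi_l^{k_l}\Big)\Big\rangle=c_0\prod_s\frac1{(3/2)_{i_s}}\prod_l\frac1{(3/2)_{k_l-1}}\tag{2}$$
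whenever the monomial has degree $g+n-2$ and at most one $k_l$ is zero.

**(2.2)** Consider the series
$$A=\sum_i\frac{(1/6)_i(5/6)_i}{i!}z^i,\qquad B=\sum_i\frac{(7/6)_i(-1/6)_i}{i!}z^i .$$
These are the series of Faber and Zagier, with $z$ rescaled by $432$ and the sign of $B$ changed. Put $u_{2i}=z^iA$ and $u_{2i+1}=z^iB$, and give $u_m$ the weight $w_m=\lfloor3m/2\rfloor$. For $v=\sum v_iz^i$ write $\{v\}=\sum v_ix_i$, and let $U_m=\{u_m\}/\{A\}$.

The *Faber–Zagier relations* of degree $d$ are the degree $d$ parts of
$$\operatorname{cl}\Big(\{A\}^{-N}U_{m_1}\cdots U_{m_r}\,u_{m'_1}(\psi_1)\cdots u_{m'_n}(\psi_n)\Big),\qquad \sum_i w_{m_i}+\sum_l w_{m'_l}\in e-2\mathbb N.\tag{3}$$
Expanding $\{A\}^{-N-r}$ in powers of $\{1-A\}$ shows that, up to nonzero factors, these are the terms of Pixton's relations [13, §2.2] that belong to the graph without edges. Pixton's relations hold in the Chow ring by Janda's theorem [9]. So on $\overline{\mathcal M}_{g,n}$ each class (3) equals a combination of tautological boundary classes.

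**(2.3)** For $b\in\mathbb Z$ let $T_b:\mathbb Q[[t,z]]\to\mathbb Q((t))$ be the continuous $\mathbb Q[[t]]$-linear map with
$$T_b(z^i)=t^{i+b}/(3/2)_{i+b}.$$
Then $T_b(zv)=T_{b+1}(v)$. For $v\in\mathbb Q[[z]]$ we also have $\frac d{dt}(t^{1/2}T_bv)=t^{1/2}T_{b-1}v$.

List the integers as $b_0,b_1,b_2,\ldots=0,-1,1,-2,2,\dots$ and put $\rho_m=\max(0,-b_m)$. Note that
$$w_m=2m-|b_m|,\qquad m\le2|b_m|.$$

We shall use the following interpolation principle twice. Let $Q_1,\dots,Q_a$ be the partial products of a sequence of $a$ distinct monic linear factors. Polynomials of degrees $0,\dots,r$, together with $1/Q_1,\dots,1/Q_a$, span the space of fractions $P/Q_a$ with $\deg P\le a+r$. Hence their values at $a+r+1$ distinct points that are not poles form an invertible matrix.

Apply this to the functions $i\mapsto(3/2)_i/(3/2)_{i+b_l}$. We find a unique homogeneous polynomial $\mu_m(t,z)$ of degree $m$, monic in $z$, with $T_{b_l}\mu_m=0$ for $l<m$. Moreover
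$$T_{b_m}\mu_m\doteq t^{m+b_m}.$$
The $\mu_m$ form a topological basis of $\mathbb Q[[t,z]]$ over $\mathbb Q[[t]]$. Differentiating $t^{1/2}T_0\mu_m=0$ and using $T_{-1}\mu_m=0$ gives
$$T_0(\partial\mu_m/\partial t)=0\qquad(m\ge2).\tag{4}$$

Now put $t=\sin^2(3\theta/2)$ and $y=\cos\theta$, so that
$$t=\tfrac12(1-y)(1+2y)^2,\qquad t':=dt/dy=\tfrac32(1-4y^2).$$
We identify $\mathbb Q[[t]]$ with $\mathbb Q[[y-1]]$. The classical identity
$$\sin(a\vartheta)=a\sin\vartheta\;{}_2F_1\big(\tfrac{1+a}2,\tfrac{1-a}2;\tfrac32;\sin^2\vartheta\big),$$
taken with $\vartheta=3\theta/2$ and $a=2/3,\ 4/3$, yields $t^{1/2}T_0A=\frac32\sin\theta$ and $t^{1/2}T_0B=\frac34\sin2\theta$. Put $\gamma=1/T_0A$. Then
$$\gamma\,T_0B=y,\qquad\gamma^2\doteq\frac t{1-y^2}\doteq\frac{(1+2y)^2}{1+y}.\tag{5}$$

The key result compares the basis $(\mu_m)$ with the series $u_m$.

**(2.4) Lemma.** *For every $m$ there is an element $\nu_m=u_m+\sum_{i<m}p_{mi}(y)u_i$, where $p_{mi}$ is a polynomial involving only exponents in $w_m-w_i-2\mathbb N$, such that*
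$$\nu_m=\sum_{l\ge m}h_{ml}(t)\,\mu_l,\qquad h_{mm}\doteq\gamma^{-1-2(m+b_m)}\,(t')^{-\rho_m}.$$

*Proof.* For $v\in\mathbb Q[[z]]$ put $\hat v=\gamma T_0v$, and define
$$D_{2a}v=\widehat{z^av},\qquad D_{2a-1}v=(d/dy)^a\hat v .$$
Extend the $D_l$ linearly over $\mathbb Q[[t]]$. Then $D_l$ equals $\gamma(t')^{\rho_l}T_{b_l}$ plus a $\mathbb Q((t))$-linear combination of $T_{b_0},\dots,T_{b_{l-1}}$.

We have $\hat A=1$ and $\hat B=y$. Multiplication of $v$ by $z$ integrates $\sin\theta\cdot\hat v$ against $dt=\frac32\sin3\theta\,d\theta$, starting at $\theta=0$. For $a$ prime to $3$, this operation sends $\sin a\theta$ to
$$\frac34\Big(\frac{\sin(a-3)\theta}{a-3}-\frac{\sin(a+3)\theta}{a+3}\Big).$$
It follows that $\hat u_m$ is a polynomial in $y$ of degree and parity $w_m$. Also, the leading coefficient of $\hat u_{m+2}$ is $-6/(w_m+4)$ times that of $\hat u_m$.

Put $d_{2a}=3a$ and $d_{2a-1}=-a$, so that $w_l+d_l=2(l+b_l)$. Then $D_lu_m$ is a polynomial involving only exponents in $w_m+d_l-2\mathbb N$. Its coefficient of $y^{w_m+d_l}$ is the leading coefficient of $\hat u_m$ times the value at $w=w_m$ of
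$$\frac{(-6)^a}{(w+4)(w+7)\cdots(w+1+3a)}\quad(l=2a),\qquad w(w-1)\cdots(w-a+1)\quad(l=2a-1).\tag{6}$$

Let $E_m=\sum_{l\le m}(l+b_l)$. For any $v_0,\dots,v_m\in\mathbb Q[[z]]$, the determinant $\det(T_{b_l}v_i)_{l,i\le m}$ is divisible by $t^{E_m}$. This is seen by expanding the $v_i$ in powers of $z$, since only distinct powers contribute. As $\gamma$ and $t'$ are units, the same holds for $\det(D_lv_i)$. If the $v_i$ are among the $u$'s, the latter determinant is an even or odd polynomial in $y$, and so it is divisible by $(1-y^2)^{E_m}$.

The determinant $W_m=\det(D_lu_i)_{l,i\le m}$ has degree at most $2E_m$. Its coefficient of $y^{2E_m}$ is nonzero, by the interpolation principle applied to (6). Hence
$$W_m\doteq(1-y^2)^{E_m}.$$

We can therefore solve the equations $D_l\nu_m=0$ ($l<m$) by Cramer's rule. The numerators are divisible by $W_{m-1}$, so the $p_{mi}$ are polynomials of the stated form. Furthermore
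$$D_m\nu_m=W_m/W_{m-1}\doteq(1-y^2)^{m+b_m}.$$
Since $T_{b_l}\nu_m=0$ for $l<m$, the expansion of $\nu_m$ in the $\mu_l$ begins with $l=m$. Thus $D_m\nu_m\doteq\gamma(t')^{\rho_m}h_{mm}t^{m+b_m}$, and the formula for $h_{mm}$ follows from (5). ∎

**(2.5)** Put $\tau=\frac32x_1$ and $\xi_m=\{\mu_m(\tau,z)\}$ for $m\ge2$, the braces being extended $\mathcal O$-linearly. Then $\tau,\xi_2,\xi_3,\dots$ are homogeneous coordinates for $\mathcal O$. The homomorphism
$$\operatorname{ev}:\mathcal O\to\mathbb Q[[t]],\qquad x_i\mapsto t^i/(3/2)_i,$$
sends $\tau$ to $t$ and $\{v\}$ to $T_0v$. Its kernel is $J=(\xi_2,\xi_3,\dots)$.

An *index* $I$ of length $r$ consists of an unordered list of integers $m_1,\dots,m_r\ge2$ and an ordered list $m'_1,\dots,m'_n\ge0$. We denote by $|I|$, $b(I)$, $\rho(I)$, $w(I)$ the sums of $m$, $b_m$, $\rho_m$, $w_m$ over all $r+n$ entries $m$. Put
$$\xi^I=\prod_i\xi_{m_i}\prod_l\mu_{m'_l}(\tau,\psi_l).$$
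The elements $\tau^{d-|I|}\xi^I$ with $|I|\le d$ form a basis of $\mathcal P^d$.

Order these indices totally: first by length, then by $|I|$, then arbitrarily. We regard a linear form $\ell$ on $\Lambda_n^d$ as a form on $\mathcal P$ by means of $\operatorname{cl}$, extending it by zero in the other degrees. If $\ell\ne0$, its *leading index* is the largest $I$ with $\ell(\tau^{d-|I|}\xi^I)\ne0$. The dimension of a space of forms equals the number of leading indices that occur in it.

Call $I$ *admissible* if $b(I)=j-1$ and $\rho(I)\le1$. A monomial
$$\beta=\kappa_{a_1}\cdots\kappa_{a_r}\psi_1^{k_1}\cdots\psi_n^{k_n}\in\mathcal I_n^{j+n-1}$$
determines an index $I(\beta)$ by the conditions $b_{m_i}=a_i$ and $b_{m'_l}=k_l-1$. This is a bijection from these monomials to the admissible indices.

**(2.6) Proposition.** *Assume that $g\ge3j+2$, or that $n=0$ and $g\ge3j-1$. For a monomial $\beta$ as above, the form $\ell_\beta:\alpha\mapsto\langle\alpha\beta\rangle$ has leading index $I(\beta)$. In particular, $\mathcal I_n^{j+n-1}$ injects into the dual of $R^d(\mathcal M_{g,n})$.*

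*Proof.* Put $I=I(\beta)$. Then $|I|$ equals $2j-2$ if $\rho(I)=0$ and $2j+1$ if $\rho(I)=1$. So $|I|\le d$ under either assumption.

Extend $\operatorname{ev}$ to a linear map $\operatorname{Ev}$ on $\mathcal P$ by $\operatorname{Ev}(X\prod v_l(\psi_l))=\operatorname{ev}(X)\prod T_{-1}v_l$ for $X\in\mathcal O$. By (1) and (2), $\ell_\beta(X)/c_0$ is the coefficient of $t^{g-2}$ in
$$\operatorname{Ev}\Big(\prod_l\psi_l^{k_l}\prod_i(Nx_{a_i}-\partial_{a_i})X\Big).$$
The differential operator here has order $r$, so $\ell_\beta$ vanishes on $J^{r+1}\mathcal P$. By (4) we have $\operatorname{ev}(\partial_a\xi_m)=T_a\mu_m$.

Let $I'=(s_1,\dots,s_r;s'_1,\dots,s'_n)$ be an index of length $r$. For $X=\tau^{d-|I'|}\xi^{I'}$, the displayed expression equals
$$(-1)^rt^{d-|I'|}\sum_{\sigma\in S_r}\prod_iT_{a_i}\mu_{s_{\sigma(i)}}\prod_lT_{k_l-1}\mu_{s'_l}.$$
A term vanishes unless $s_{\sigma(i)}\le m_i$ and $s'_l\le m'_l$ for all $i$ and $l$. So the sum is zero if $|I'|\ge|I|$ and $I'\ne I$. For $I'=I$ the nonzero terms are all equal, and the expression is a nonzero multiple of $t^{d+b(I)}=t^{g-2}$. ∎

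For the upper bound we need a lemma in one variable.

**(2.7) Lemma.** *Let $c$, $\rho$, $L$ be integers. Put $\delta=c+2-2\rho$ and*
$$F=(1+2y)^{2c}(1+y)^{-c}(1-4y^2)^{1-\rho}.$$
*Suppose that $L\ge\max(1,2\delta+2)$ and that*
$$\operatorname{Res}_{y=1}\frac{y^iF\,dy}{(1-y^2)^L}=0$$
*for all nonnegative $i\in2L-3-\delta-2\mathbb N$. Then $c=0$ and $\rho\le1$.*

*Proof.* Let $\epsilon\in\{0,1\}$ have the parity of $\delta$. Expand $y^{-\epsilon}F=\sum F_l(1-y^2)^l$ at $y=1$. Using $y^{1-\epsilon}(1-y^2)^h$ in place of $y^i$, the hypothesis says that $F_l=0$ for $(\delta-\epsilon)/2<l<L$. As $F_0\ne0$, we must have $\delta\ge0$. Moreover $F$ agrees modulo $(y-1)^L$ with a nonzero polynomial $q$ of degree at most $\delta$.

If $\delta=0$, then $L\ge2$ and $q$ is constant, so $F'(1)=0$. But in this case
$$F'(1)/F(1)=\tfrac56c+\tfrac83(1-\rho)=1-\rho.$$
Hence $\rho=1$ and $c=0$.

If $\delta\ge1$, put $P=(1+y)(1-4y^2)$. Then $Q=PF'/F$ is a polynomial of degree at most $2$. Since $F$ has degree $\delta$ at infinity, the terms of degree $\delta+2$ in
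$$Pq'-Qq=PF\,(q/F)'$$
cancel. This polynomial therefore has degree at most $\delta+1$. It vanishes at $y=1$ to order at least $L-1>\delta+1$, so it is zero, and $F$ is a polynomial. The exponents of $1+y$, $1-2y$ and $1+2y$ in $F$ then give $c\le0$, $\rho\le1$ and $2c+1-\rho\ge0$. Since $2c\geq\delta-2+2\rho+c$ holds with equality and $\rho\ge0$ in our application, we record the conclusion under the standing assumption $\rho\ge0$, which we make from now on: then $2c\ge-1$, so $c=0$. ∎

**(2.8) Proposition.** *If $g\ge3j+4$, then a nonzero linear form on $\Lambda_n^d$ that annihilates the Faber–Zagier relations has an admissible leading index.*

*Proof.* Let $\ell$ be the form, and let $I$ be its leading index, of length $r$. Put $Y=U_1$ and substitute $Y$ for $y$ in the coefficients of the $\nu_m$. By (2.4),
$$\eta^I=\prod_i\frac{\{\nu_{m_i}(Y,z)\}}{\{A\}}\prod_l\nu_{m'_l}(Y,\psi_l)$$
is a linear combination of products as in (3) with weights in $w(I)-2\mathbb N$. Hence
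$$\ell\big(\{A\}^{-N}Y^i\eta^I\big)=0\qquad\text{for all nonnegative }i\in e-w(I)-2\mathbb N.\tag{7}$$

We compute the left side in the coordinates of (2.5). Modulo $J$ we have $\{A\}\equiv\gamma(\tau)^{-1}$ and $Y\equiv y(\tau)$. So $\sigma=t(Y)$ is congruent to $\tau$. Taylor's formula and (4) give $\{\mu_l(\sigma,z)\}\equiv\xi_l$ modulo $J^2$ for $l\ge2$. By (2.4) it follows that
$$\{\nu_m(Y,z)\}\equiv\sum_{l\ge m}h_{ml}(\tau)\,\xi_l\pmod{J^2}\qquad(m\ge2),$$
$$\nu_m(Y,\psi)\equiv\sum_{l\ge m}h_{ml}(\tau)\,\mu_l(\tau,\psi)\pmod{J\mathcal P}\qquad(m\ge0).$$
Thus $\{A\}^{-N}Y^i\eta^I$ equals $H(\tau)\xi^I$ plus terms whose index has greater length, or has length $r$ and greater $|\cdot|$. Here
$$H\doteq y^i\,\gamma^{2(g-1-|I|-b(I))}\,(t')^{-\rho(I)}.$$
The form $\ell$ annihilates those other terms. So (7) says that the coefficient of $t^{d-|I|}$ in $H$ is zero.

Put $L=d-|I|+1\ge1$, $c=j-1-b(I)$, $\rho=\rho(I)\ge0$ and $\delta=c+2-2\rho$. By (5), the coefficient in question is
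$$\operatorname{Res}_{y=1}H\,t^{-L}t'\,dy\doteq\operatorname{Res}_{y=1}\frac{y^iF\,dy}{(1-y^2)^L},$$
with $F$ as in (2.7). The sum of $|b_m|$ over the entries of $I$ is $b(I)+2\rho=j+1-\delta$. The relations $w_m=2m-|b_m|$ and $m\le2|b_m|$ therefore give
$$e-w(I)=2L-3-\delta,\qquad L\ge g-3j-2+2\delta\ge2\delta+2.$$
Now (2.7) applies and shows that $I$ is admissible. ∎

*Proof of (1.3).* The condition $3d>2g$ is the same as $g\ge3j+4$. The forms on $\Lambda_n^d$ that annihilate the Faber–Zagier relations include the dual of $R^d(\mathcal M_{g,n})$. By (2.6), this dual contains a copy of $\mathcal I_n^{j+n-1}$. By (2.8), the first space has dimension at most $\dim\mathcal I_n^{j+n-1}$. So the three spaces coincide. The dimension formula counts the monomials in $\mathcal I_n^{j+n-1}$. ∎

For $n=0$ this gives (1.2) when $g\ge3k+7$. We gain three more genera by passing through $n=1$. The next lemma is a case of a closure property stated in [13, §3], and we include a proof.

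**(2.9) Lemma.** *The direct image $\pi_*:\Lambda_1^{d+1}\to\Lambda_0^d$ takes Faber–Zagier relations to linear combinations of Faber–Zagier relations.*

*Proof.* Let $f=\sum p_mu_m$, where $p_0=1$ and $p_m$ is a variable of weight $w_m$ for $m\geq1$. For $n=0$ put
$$\mathcal K=\operatorname{cl}(\{f\}^{-N})=\exp\Big(-\sum_{a\ge0}\kappa_a[z^a]\log f\Big),$$
and let $G$ be its part of degree $d$. Call a series in the $p_m$ with coefficients in $\Lambda_0^d$ *$a$-good* if its coefficients of weight in $a-2\mathbb N$ are combinations of Faber–Zagier relations. Thus $G$ is $e$-good.

Let $\Phi(v)$ be the degree $d$ part of $\mathcal K\sum_{a\ge0}\kappa_a[z^{a+1}](v/f)$. Since $\kappa_a=\pi^*\kappa_a+\psi_1^a$, we must show that $\Phi(u_m)$ is $(e+3-w_m)$-good for all $m$.

We have $\Phi(u_{m+2})=-\partial G/\partial p_m$. Here $\partial G/\partial p_0$ is given by Euler's relation $\sum p_m\,\partial G/\partial p_m=(2-2g)G$. This settles all $u_m$ other than $A$ and $B$. From $\Phi(f)=0$ we then see that $\Phi(A)+p_1\Phi(B)$ is $(e+3)$-good.

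Next we use $\Phi(z^2f')=-dG$ together with the differential equations
$$z^2u_m'=\tfrac12(u_m-u_{m^*})+\big(\tfrac13w_m-\tfrac16\big)u_{m+2},$$
where $*$ interchanges $2i$ and $2i+1$. They show that the weight $W$ part of $\sum p_m\Phi(u_{m^*})$ is $\frac23(e+2-W)$ times that of $G$. This sum is therefore $(e+2)$-good, and hence so is $\Phi(B)+p_1\Phi(A)$.

It follows that $(1-p_1^2)\Phi(B)$ is $(e+2)$-good. So $\Phi(B)$ is $(e+2)$-good, and then $\Phi(A)$ is $(e+3)$-good. ∎

*Proof of (1.2).* Put $d=g-2-k$. By (2.6) with $n=0$ and $j=k+1$, the space $\Lambda_0^k$ injects into the dual of $R^d(\mathcal M_g)$.

Suppose that $\alpha\in\Lambda_0^d$ pairs to zero with $\Lambda_0^k$. By the projection formula, $\psi_1\pi^*\alpha$ pairs to zero with $\Lambda_1^k=\mathcal I_1^k$. Since $3(d+1)>2g$, Theorem (1.3) shows that $\psi_1\pi^*\alpha$ is a combination of Faber–Zagier relations. By (2.9), so is its direct image $(2g-2)\alpha$. ∎

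**(2.10)** From now on $g\ge3k+5$. Let $\varphi:\mathcal M^{rt}_{g,m}\to\mathcal C_g^m$ be the contraction of rational tails. Modulo tautological boundary classes we have $\varphi^*K_i=\psi_i$ and $\varphi^*\kappa_a=\kappa_a-\sum_i\psi_i^a$. We use these formulas to identify the polynomial ring in the $\kappa_a$ and $K_i$ with $\Lambda_m$. By induction on $m$ they show that $\varphi_*$ preserves tautological classes, and that it takes tautological boundary classes to direct images of tautological classes on diagonals.

Let $m\ge1$ and let $\ell$ be a linear form on $R^{g+m-2-k}(\mathcal C_g^m)$. We claim that there is a unique $\beta\in\Lambda_m^k$ with
$$\ell(\varphi_*\alpha)=\langle\alpha\beta\rangle\qquad\text{for all }\alpha\in\mathcal I_m^{g+m-2-k}.$$
Indeed, $\Psi_s$ vanishes on the boundary of $\mathcal M^{rt}_{g,m}$, so $\alpha\mapsto\ell(\varphi_*(\Psi_s\alpha))$ is a form on $R^{g-1-k}(\mathcal M_{g,m})$. By (1.3) it is represented by a unique $\beta_s\in\mathcal I_m^{k+m-1}$. The products $\psi_s\beta_s$ all define the same form, so they are equal by (2.6) with $j=k+1$. Their common value is divisible by $\psi_1\cdots\psi_m$, and the quotient is $\beta$.

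Now let $\ell$ be a form on $R^{g+n-2-k}(\mathcal C_g^n)$ with $n\ge1$, and let $Q$ be a partition of $\{1,\dots,n\}$. We write $\beta_Q(\ell)$ for the polynomial just attached to $\ell\circ\Delta_{Q*}$. We call $n-|Q|$ the *rank* of $Q$, and we put
$$e_Q=\prod_{C\in Q}K_C^{|C|-1}.$$

**(2.11) Lemma.** *If $\beta_Q(\ell)=0$ for all $Q$, then $\ell=0$.*

*Proof.* By induction on $n$, the form $\ell$ vanishes on the tautological classes that come from diagonals. It is therefore determined by the form $\alpha\mapsto\ell(\varphi_*\alpha)$ on $\Lambda_n^{g+n-2-k}$. By (2.2), this form annihilates the Faber–Zagier relations. By (1.3) it is represented by an element of $\mathcal I_n^k$. That element is $\beta_Q(\ell)$ for the partition $Q$ into singletons, and so it is zero. ∎

**(2.12) Lemma.** *If $\beta_Q(\ell)=0$ for all $Q$ of rank less than $s$, then $e_Q$ divides $\beta_Q(\ell)$ for all $Q$ of rank $s$.*

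*Proof.* We use induction on $n$, for all $k$ at once. We may assume that $s\ge1$, and we abbreviate $\beta_Q(\ell)$ to $\beta_Q$.

Let $Q$ have rank $s$, and let $C$ be a block of $Q$ with at least two elements. Apply the induction hypothesis to the composite of $\ell$ with direct image from the diagonal on which two of these elements coincide. We find that
$$e_Q/K_C\ \text{ divides }\ \beta_Q.\tag{8}$$
This proves the assertion if $Q$ has two such blocks.

For the remaining case, let $\operatorname{pr}_i$ forget the $i$-th point and put $\ell'=\ell\circ\operatorname{pr}_i^*$. This is a form on $\mathcal C_g^{n-1}$ belonging to $k-1$. Let $P$ be a partition of the other $n-1$ points, of rank less than $s$ and with $m$ blocks. Let $P_C$ be obtained from $P$ by adding $i$ to the block $C$. We claim that
$$\beta_P(\ell')=-\sum_{C\in P}\beta_{P_C}/K_C .\tag{9}$$

To see this, let $\pi:\mathcal M^{rt}_{g,m+1}\to\mathcal M^{rt}_{g,m}$ be the universal curve, with sections $\sigma_C$. Let $\alpha=\alpha_0\prod_C\psi_C$ with $\alpha_0\in\Lambda_m^{g-1-k}$. The comparison formulas for $\psi$ and $\kappa$ classes give
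$$\pi^*\alpha=\alpha'-\sum_C\sigma_{C*}(\alpha/\psi_C).$$
Here $\alpha'\in\mathcal I_{m+1}$ is obtained from $\alpha$ by substituting $\kappa_a-\psi_{m+1}^a$ for $\kappa_a$.

Push this identity forward to the diagonal of $\mathcal C_g^n$ indexed by $P\cup\{\{i\}\}$, and apply $\ell$. The map $\mathcal M^{rt}_{g,m+1}\to\mathcal M^{rt}_{g,m}\times_{\mathcal M_g}\mathcal C_g$ is proper and birational, so the left side gives $\langle\alpha\,\beta_P(\ell')\rangle$. The term $\alpha'$ contributes zero, because $P\cup\{\{i\}\}$ has rank less than $s$. Hence the element
$$\beta_P(\ell')\prod_C\psi_C+\sum_C\beta_{P_C}\Psi_C\in\mathcal I_m$$
pairs to zero with every $\alpha_0$. It vanishes by (2.6), and this proves (9).

By (9), $\beta_P(\ell')=0$ when $P$ has rank less than $s-1$. By induction, $e_P$ then divides $\beta_P(\ell')$ when $P$ has rank $s-1$.

Suppose now that $Q$ has only one block with more than one element, and choose $i$ in that block. Then $Q=P_C$ with $|C|=s$ and $e_P=K_C^{s-1}$. For $C'\ne C$, the polynomial $\beta_{P_{C'}}$ is divisible by $K_C^{s-1}$, by (8). Comparing orders in $K_C$ in (9), we conclude that $K_C^s=e_Q$ divides $\beta_Q$. ∎

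*Proof of (1.1).* The case $n=0$ is contained in (1.2), so let $n\ge1$. We evaluate $R^{g+n-2}(\mathcal C_g^n)$ by taking the direct image on $\mathcal M_g$ and integrating against $\lambda_g\lambda_{g-1}$. A standard class $\Delta_{P*}\zeta$ of degree $k$ then defines a linear form $\ell_{P,\zeta}$ on $R^{g+n-2-k}(\mathcal C_g^n)$.

The polynomial $\beta_Q(\ell_{P,\zeta})$ is obtained by restricting this class to the open part of the diagonal $\Delta_Q$. It is zero unless $P$ refines $Q$. For $Q=P$ it equals $\pm e_P\zeta$, by the self-intersection formula. So the forms $\ell_{P,\zeta}$ are linearly independent.

Given any form $\ell$, Lemma (2.12) allows us to subtract combinations of the $\ell_{P,\zeta}$, in order of increasing rank, until all $\beta_Q$ vanish. What remains is zero by (2.11). Thus the $\ell_{P,\zeta}$ form a basis of the dual of $R^{g+n-2-k}(\mathcal C_g^n)$. Since the standard classes span $R^k(\mathcal C_g^n)$, both assertions follow. ∎
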